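\documentclass[12pt]{amsart}
\usepackage{enumerate,amssymb,geometry}
\usepackage[all]{xy}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Der}{D}
\newcommand{\MH}{\mathrm{MH}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MSp}{\mathrm{MSp}^{\mathrm{top}}}
\newcommand{\BGL}{\mathrm{BGL}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\kw}{\mathrm{kw}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\HW}{\mathrm{HW}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\EM}{\mathrm{H}}
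\newcommand{\gl}{\mathrm{gl}_1}
\newcommand{\Un}{\mathbf{1}}
\newcommand{\Su}{\Sigma^{\infty}}
\newcommand{\Sup}{\Sigma^{\infty}_+}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Zt}{\mathbb{Z}_{(2)}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Uni}{\mathcal{U}}
\newcommand{\hypo}{\mathfrak{o}}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
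\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheoremstyle{par}{}{}{}{}{}{.}{ }{}
\theoremstyle{par}
\newtheorem{para}[theorem]{}
\numberwithin{equation}{theorem}

\newcommand{\rref}[1]{(\ref{#1})}
\newcommand{\dref}[2]{(\ref{#1}.\ref{#2})}

\begin{document}

\begin{abstract}
We prove that over any base the $\eta$-periodic motivic stable homotopy category is algebraic at the prime $2$: it is the derived category of a differential graded category. Over a field of characteristic not two we compare it with dg modules over a quantum Weyl algebra. This gives a universal coefficient theorem in general, and a complete model for the cellular objects over $\mathbb{R}$, $\mathbb{C}$ and further fields. Finally we describe the coefficient ring of the universal $\eta$-periodic theory with Pontryagin classes, which turns out to be governed by topological symplectic cobordism.
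\end{abstract}

\title[Algebraicity of $\eta$-periodic motivic spectra]{Algebraicity of $\eta$-periodic motivic spectra and hyperbolic cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
Let $S$ be a base scheme. Inverting the Hopf map $\eta$ in the motivic stable homotopy category $\SH(S)$ annihilates the cohomology theories which have Chern classes, and retains those of a quadratic nature, such as Witt groups. Haution \cite{Hau} showed that the role of Chern classes is then taken over by Pontryagin classes. He identified the structure which produces them, called a hyperbolic orientation, and constructed the universal example $\MH[\eta^{-1}]$. The coefficient ring of this spectrum is not determined there, and neither is it decided whether hyperbolic orientability is really weaker than symplectic orientability. Both problems are instances of a larger one: what kind of category is $\SH(S)[\eta^{-1}]$, and how does one compute in it?

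Away from the prime $2$ the answer is due to Bachmann \cite{Bac-real}. One obtains sheaves of spectra on the real spectrum of $S$, hence over $\Rr$ the whole of odd-primary stable homotopy theory. At the prime $2$, where the arithmetic of quadratic forms is located, the known results are mostly computations. After work of Andrews--Miller \cite{AM}, Ormsby--R\"ondigs \cite{OR} and others, Bachmann and Hopkins \cite{BH} found the homotopy groups of the $\eta$-periodic sphere over all fields of characteristic not two (see \cite{Bac-Dedekind} for Dedekind domains containing $1/2$). They used a resolution which, as they point out, resembles that of the $K(1)$-local sphere. One might therefore expect the $2$-local category to be of a topological nature as well. Our main result states the opposite (see \rref{th:linear}):

\begin{thm}
\label{intro:linear}
Let $S$ be a noetherian scheme of finite dimension. The endomorphism spectrum of the unit of $\SH(S)[\eta^{-1}]_{(2)}$ receives a morphism of $E_2$-rings from the Eilenberg--Mac Lane spectrum $\EM\Zt$, naturally in $S$. In particular the $\infty$-category $\SH(S)[\eta^{-1}]_{(2)}$ is the derived category of a dg category over $\Zt$.
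\end{thm}

The theorem concerns all $\eta$-periodic $2$-local spectra, cellular or not, and $2$ need not be invertible on $S$. It implies that such a spectrum is a natural direct summand of its $\Ab^1$-homology spectrum \rref{cor:Hurewicz}. It also shows that real points are the only obstruction to algebraicity (see \rref{cor:nonreal}):

\begin{cor}
The $\infty$-category $\SH(S)[\eta^{-1}]$ is the derived category of a dg category if and only if no residue field of $S$ can be ordered.
\end{cor}

The proof of Theorem~\ref{intro:linear} uses no computation of motivic homotopy groups. The multiplication on the augmentation ideal of the group algebra $\Sup \Gm$ is the Hopf map. Once $\eta$ is inverted this ideal acquires a unit, and splits off as a commutative algebra. The resulting character of $\Gm$ exhibits $-1$ as a strict unit of the sphere, and this is enough to apply Mahowald's description of $\EM\Zt$ as a Thom spectrum.

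The closest earlier result that we know is the theorem of Taylor--Williams \cite{TW} that $L$-theory spectra are $2$-locally of Eilenberg--Mac Lane type, with its multiplicative refinement by Hebestreit--Land--Nikolaus \cite{HLN}. The latter also relies on Mahowald's theorem, but passes through the orientation of $L$-theory by manifolds. Let us also note that when $2=0$ in the $\eta$-periodic sphere, for instance over $\mathbb{C}$, linearity over $\Ff_2$ is an immediate consequence of the Hopkins--Mahowald theorem. The content of Theorem~\ref{intro:linear} lies in bases such as $\Rr$, $\Qq$ or $\Zz$.\\

Next we make the algebra explicit. Consider the graded quantum Weyl algebra
\[
\Ac = \Zt\langle \beta,\varphi\rangle/(\varphi\beta-9\beta\varphi-8), \qquad \deg\beta=4, \quad \deg\varphi=-4.
\]
Let $\Dc$ be the derived category of those dg $\Ac$-modules on whose homology $\varphi$ is locally nilpotent. We write $W(k)$ for the Witt ring of a field $k$, and $\kw$ for $2$-local connective Witt theory. Combining Theorem~\ref{intro:linear} with the resolution of Bachmann--Hopkins, we obtain (see \rref{th:model}):

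\begin{thm}
\label{intro:model}
Let $k$ be a field of characteristic not two. There is an adjunction
\[
F \colon \Dc \rightleftarrows \SH(k)[\eta^{-1}]_{(2)} : G
\]
such that $F(\Ac/\Ac\varphi)$ is the sphere, the homology of $G(X)$ is $\kw_*(X)$, and
\[
GF(M) \simeq M \Lotimes_{\Zz} W(k).
\]
When $k=\Rr$, the functor $F$ is an equivalence onto the category of cellular spectra.
\end{thm}

After replacing $\Ac$ with $W(k)\otimes\Ac$, the last assertion also holds over $\mathbb{C}$ and the other fields listed in \rref{ex:fields}. The theorem is in the spirit of Bousfield's classification of $K$-local spectra at an odd prime \cite{Bou}, and of the algebraic description of cellular modules over the cofibre of $\tau$ by Gheorghe--Wang--Xu \cite{GWX}. Like the second and unlike the first, it holds at the level of $\infty$-categories.\\

In the last section we return to Pontryagin classes. We show that $\MH[\eta^{-1}]_{(2)}$ is the image under $F$ of the module $\ku_{4*}(\MSp)_{(2)}$, where $\MSp$ is the \emph{topological} symplectic cobordism spectrum and $\ku$ is connective complex $K$-theory. This leads to the ring
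\[
\Lambda=\bigoplus_{n\geq 0}\Lambda_n, \qquad \Lambda_n=\Ext^{0,4n}_{\MU_*\MU}(\MU_*,\MU_*\MSp),
\]
the zero line of the Adams--Novikov spectral sequence, which is familiar from the theory of two-valued formal groups initiated by Buchstaber--Novikov \cite{BN}. The group $\Lambda_n$ is free of rank $p(n)$, the number of partitions of $n$. We prove (see \rref{th:MH}):

\begin{thm}
\label{intro:MH}
There are finite abelian $2$-groups $C_n$ such that, for every field $k$ of characteristic not two,
\[
\pi_m(\MH[\eta^{-1}]) \simeq
\begin{cases}
(W(k)\otimes\Lambda_n) \oplus \Tor(W(k),C_n) & \text{if $m=4n\geq 0$},\\
W(k)\otimes C_n & \text{if $m=4n-1>0$},\\
0 & \text{otherwise}.
\end{cases}
\]
The inclusion of $W(k)\otimes\Lambda$ is a ring morphism. We have $C_0=0$, and for $n \geq 1$ the group $C_n$ is a sum of exactly $p(n-1)$ nonzero cyclic groups. If $-1$ is a square in $k$, then
\[
\pi_*(\MH[\eta^{-1}]) \simeq W(k)[\beta,\,y_1,y_3,y_4,y_5,\dots,\,\sigma_0,\sigma_1,\dots]/(\beta\sigma_j,\ \sigma_i\sigma_j),
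\]
where $\deg\beta=4$, $\deg y_i=4i$ and $\deg\sigma_j=8j+3$.
\end{thm}

By contrast, the $\eta$-periodic symplectic and special linear cobordism rings are polynomial over $W(k)$ on generators of even degrees \cite{BH} (see \cite{Huang} for their relation with formal ternary laws). The classes of odd degree settle the other question mentioned above (see \rref{cor:not_Sp}):

\begin{cor}
Over a field of characteristic not two, the hyperbolically oriented ring spectrum $\MH[\eta^{-1}]$ admits no symplectic orientation.
\end{cor}

Let us indicate the limits of these results. We do not prove that the morphism of Theorem~\ref{intro:linear} can be made $E_\infty$, and we make no claim about tensor products in Theorem~\ref{intro:model}. Over a general field we do not claim that $F$ reaches all cellular spectra. The groups $C_n$ are given by explicit presentations, but we have no closed formula for the orders of their cyclic summands.

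The main external results are Mahowald's theorem \rref{p:Mahowald}, Bachmann's theorem \rref{p:real}, the facts \rref{p:BH} taken from \cite{BH}, and the facts \rref{p:Haution} taken from \cite{Hau}. Only the first of these is needed for Theorem~\ref{intro:linear}.

\section{Notation and basic facts}

\begin{para}
The base scheme $S$ is noetherian of finite dimension. We regard $\SH(S)$ as a presentably symmetric monoidal stable $\infty$-category, and write $\map(-,-)$ for mapping spectra. The Hopf map $\eta\colon\Ab^2\smallsetminus\{0\}\to\Pp^1$ is the projection. We denote by
\[
\Cc(S)=\SH(S)[\eta^{-1}]_{(2)}
\]
the category of $\eta$-periodic spectra on which the odd integers act invertibly. Both $\SH(S)[\eta^{-1}]$ and $\Cc(S)$ are compactly generated by the suspension spectra of smooth $S$-schemes. We write $\Un$ for the unit of either category, and $E_S$ for the $E_\infty$-ring of endomorphisms of the unit of $\SH(S)[\eta^{-1}]$. The corresponding ring for $\Cc(S)$ is $(E_S)_{(2)}$. The topological sphere spectrum is denoted by $\Ss$.
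\end{para}

\begin{para}
In these categories $\eta$ identifies $\Sigma^{p,q}$ with $\Sigma^{p-q}$. We therefore use a single grading, and set
\[
\pi_nX=[\Sigma^n\Un,X], \qquad A_n(X)=\pi_n(A\wedge X), \qquad A^n(X)=[X,\Sigma^nA].
\]
An object is \emph{cellular} if it belongs to the localising subcategory generated by $\Un$. A morphism between cellular objects which is bijective on $\pi_*$ is an equivalence. Over a field $k$ of characteristic not two we have $\pi_0E_k=W(k)$ by Morel's theorem (see \cite[\S1]{BH}).
\end{para}

\begin{para}
\label{p:linear}
Let $R$ be a commutative ring, and $\Cc$ a presentably symmetric monoidal stable $\infty$-category. An \emph{$R$-linear structure} on $\Cc$ will mean a morphism of $E_2$-rings $\EM R\to\End(\Un)$. By \cite[Proposition~7.1.2.6]{HA} it induces a colimit-preserving monoidal functor from the derived category $\Der(R)$ to $\End(\Un)$-modules, and thus to $\Cc$. The right adjoint
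\[
\Gamma\colon\Cc\to\Der(R)
\]
is lax monoidal, and the underlying spectrum of $\Gamma(X)$ is $\map(\Un,X)$. In particular $\Cc$ is a module over $\Der(R)$. If it is compactly generated, it is therefore the derived category of a small dg category over $R$ (see \cite{Cohn}).
\end{para}

\begin{para}
\label{p:real}
(See \cite{Bac-real}.) The category $\SH(S)[\eta^{-1},1/2]$ is equivalent to that of sheaves of $\Ss[1/2]$-modules on the real spectrum of $S$, compatibly with pullbacks and smash products. In particular it vanishes when no residue field of $S$ can be ordered. Over $\Qq$ or a real closed field it is the category of $\Ss[1/2]$-modules, and over $\Qq$ the equivalence is induced by $X\mapsto X(\Rr)$. If $k$ is a field of characteristic zero, its real spectrum is profinite and $W(k)[1/2]$ is the ring of locally constant $\Zz[1/2]$-valued functions on it. Thus
\begin{equation}
\label{eq:real_bc}
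\pi_*(X_k)=W(k)\otimes\pi_*(X) \quad \text{for $X\in\SH(\Qq)[\eta^{-1},1/2]$}.
\end{equation}
\end{para}

\section{Linearity at the prime two}
\numberwithin{theorem}{subsection}

\subsection{The sign character}
In this section we work in $\SH(S)[\eta^{-1}]$.

\begin{para}
The group law of $\Gm$ makes $A=\Sup\Gm$ an $E_\infty$-algebra. Let $I$ be the fibre of the augmentation $A\to\Un$. It is an $A$-module, and the unit of $A$ gives a decomposition $A=\Un\oplus I$. Thus $I$ is the suspension spectrum of the pointed scheme $(\Gm,1)$, and is invertible. The multiplication of $A$ restricts to a map $\mu\colon I\wedge I\to I$.
\end{para}

The next lemma is the standard description of $\eta$ as a Hopf construction.

\begin{lemma}
\label{lemm:mu}
The map $\mu$ is an equivalence.
\end{lemma}
\begin{proof}
The preimages under $\eta$ of the two standard charts of $\Pp^1$ are $\Gm\times\Ab^1$ and $\Ab^1\times\Gm$. Therefore $\eta$ is obtained by taking the homotopy pushouts of the rows in the diagram of pointed motivic spaces
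\[
\xymatrix{
\Gm \ar[d] & \Gm\times\Gm \ar[l]\ar[r]\ar[d]^{x^{-1}y} & \Gm\ar[d]\\
S & \Gm\ar[l]\ar[r] & S
}
\]
After applying $\Su$, the pushout of the upper row is the suspension of the fibre of the projection $I\oplus I\oplus(I\wedge I)\to I\oplus I$, and that of the lower row is $\Sigma I$. So $\Su\eta$ is identified with the suspension of $\mu\circ(j\wedge\id)$, where $j$ is the automorphism of $I$ induced by $x\mapsto x^{-1}$.
\end{proof}

\begin{para}
\label{p:minus_one}
For $u\in\Oc(S)^\times$, let $\langle u\rangle\in\pi_0E_S$ be the class of the homothety of ratio $u$ on the invertible object $T=\Ab^1/\Gm$. The permutation of the two coordinates of $\Ab^2$ differs from the diagonal matrix with entries $-1,1$ by a product of elementary matrices. Hence the exchange of the two factors of $T\wedge T$ is $\langle-1\rangle$. Since $\Su T\simeq\Sigma\Un$ in $\SH(S)[\eta^{-1}]$, we recover the well-known relation
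\[
\langle-1\rangle=-1\in\pi_0E_S.
\]
\end{para}

\begin{proposition}
\label{prop:chi}
There is a morphism of $E_\infty$-algebras $\chi\colon A\to\Un$ which, together with the augmentation, induces an equivalence $A\simeq\Un\times\Un$. It maps the class $[u]\in\pi_0A$ of a section $u\in\Gm(S)$ to $\langle u\rangle$.
\end{proposition}
\begin{proof}
As $I$ is invertible, by \rref{lemm:mu} there is an equivalence $\iota\colon\Un\to I$ such that $\mu\circ(\iota\wedge\id_I)=\id_I$. View $\iota$ as an element of $\pi_0A$. It acts as the identity on $I$, and as zero on $A/I=\Un$. In particular it is idempotent, and we have a decomposition of $E_\infty$-algebras
\[
A\simeq A[(1-\iota)^{-1}]\times A[\iota^{-1}],
\]
whose first projection is the augmentation. The composite $I\to A\to A[\iota^{-1}]$ is an equivalence of $A$-modules. Since $\iota$ becomes $1$ in $A[\iota^{-1}]$, the unit of that algebra is the composite of equivalences
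\[
\Un\xrightarrow{\iota}I\to A[\iota^{-1}].
\]
Thus $A[\iota^{-1}]\simeq\Un$ as $E_\infty$-algebras, and we let $\chi$ be the second projection.

By construction $\chi([u])$ is the scalar by which $[u]$ acts on $I$. The morphisms $\Gm\to\Ab^1\to S$ are $\Gm$-equivariant, so that $\Sigma I\simeq\Su T$ as $A$-modules. Therefore this scalar is $\langle u\rangle$.
\end{proof}

\begin{para}
\label{p:strict}
The constant presheaf of groups $\Oc(S)^\times$ maps to $\Gm$. Applying $\Sup$ and composing with $\chi$, we obtain by adjunction a morphism of $E_\infty$-rings $\Ss[\Oc(S)^\times]\to E_S$. Equivalently, we have a morphism of connective spectra
\begin{equation}
\label{eq:strict}
\EM(\Oc(S)^\times)\to\gl(E_S)
\end{equation}
to the spectrum of units, which is given on $\pi_0$ by $u\mapsto\langle u\rangle$.
\end{para}

\subsection{The linear structure}

\begin{para}
\label{p:Mahowald}
(See \cite{Mah,CMT}, and \cite{AB} for the multiplicative theory of Thom spectra.) Let $g\colon S^3\to\Omega^\infty\Sigma^3\gl(\Ss)$ represent $-1\in\pi_0(\Ss)^\times$, and let $S^3\langle3\rangle$ be the fibre of the fundamental class $S^3\to K(\Zz,3)$. Mahowald's theorem asserts that the Thom spectrum of the $E_2$-map
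\[
\Omega^2g\colon\Omega^2S^3\to\BGL_1(\Ss)
\]
is $\EM\Ff_2$, and that the $2$-localisation of the Thom spectrum of its restriction to $\Omega^2(S^3\langle3\rangle)$ is $\EM\Zt$. These are equivalences of $E_2$-rings, because a discrete $E_2$-ring is determined by its ring $\pi_0$.
\end{para}

\begin{theorem}
\label{th:linear}
The category $\Cc(S)$ admits a $\Zt$-linear structure, natural in $S$.
\end{theorem}
\begin{proof}
Pullback functors are symmetric monoidal, hence induce morphisms of $E_\infty$-rings $E_{\Spec\Zz}\to E_S$. So we may assume that $S=\Spec\Zz$, and write $E=E_S$. Compose \eqref{eq:strict} with the map induced by $\Zz\to\Oc(S)^\times$, $n\mapsto(-1)^n$. By \rref{p:minus_one} the resulting morphism $\EM\Zz\to\gl(E)$ maps $1$ to $-1\in\pi_0(E)^\times$. Applying $\Omega^\infty\Sigma^3$ yields the lower arrow in the square of pointed spaces
\[
\xymatrix{
S^3\ar[r]^-g\ar[d] & \Omega^\infty\Sigma^3\gl(\Ss)\ar[d]\\
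K(\Zz,3)\ar[r] & \Omega^\infty\Sigma^3\gl(E)
}
\]
The square commutes up to pointed homotopy, since both composites represent $-1$. Hence the composite $S^3\langle3\rangle\to\Omega^\infty\Sigma^3\gl(E)$ is null as a pointed map.

Set $Y=\Omega^2(S^3\langle3\rangle)$, and let $M$ be the Thom spectrum of $Y\to\BGL_1(\Ss)$. We have shown that $Y\to\BGL_1(E)$ is null as an $E_2$-map. Its Thom spectrum $E\wedge M$ is thus equivalent to $E\wedge Y_+$ as an $E_2$-ring. Collapsing $Y$ to a point, we obtain morphisms of $E_2$-rings
\begin{equation}
\label{eq:Thom}
M\to E\wedge M\simeq E\wedge Y_+\to E.
\end{equation}
We conclude by localising at $2$ and applying \rref{p:Mahowald}.
\end{proof}

In view of \rref{p:linear}, this proves Theorem~\ref{intro:linear}. In the next statement $\EM\Zz$ is the topological Eilenberg--Mac Lane spectrum, so that $\EM\Zz\wedge X$ represents the stable $\Ab^1$-homology of $X$.

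\begin{corollary}
\label{cor:Hurewicz}
For $X\in\Cc(S)$ there is a natural equivalence
\[
\EM\Zz\wedge X\simeq\Omega^2(S^3\langle3\rangle)_+\wedge X,
\]
and the Hurewicz map $X\to\EM\Zz\wedge X$ has a natural retraction.
\end{corollary}
\begin{proof}
The last two maps in \eqref{eq:Thom} are $E$-linear and preserve the units. We tensor them with $X$ over $E$, and note that $M\wedge X\simeq\EM\Zz\wedge X$ as $X$ is $2$-local.
\end{proof}

\begin{corollary}
\label{cor:nonreal}
The $\infty$-category $\SH(S)[\eta^{-1}]$ is the derived category of a dg category if and only if no residue field of $S$ can be ordered.
\end{corollary}
\begin{proof}
If no residue field can be ordered, then $E_S[1/2]=0$ by \rref{p:real}. Thus $2$ is nilpotent in $\pi_0E_S$, so that $\SH(S)[\eta^{-1}]=\Cc(S)$ and \rref{th:linear} applies.

Conversely, in the derived category of a dg category the endomorphism spectrum of each object is an $\EM\Zz$-algebra. So the unit $\Ss\to E_S$ factors through $\EM\Zz$. If $S$ had a point with values in a real closed field, then \rref{p:real} would give a ring morphism $E_S\to\Ss[1/2]$, and $\Ss\to\Ss[1/2]$ would factor through $\EM\Zz$. But this map is nonzero on $\pi_3$.
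\end{proof}

\subsection{Linearity over the Witt ring}

\begin{proposition}
\label{prop:W_linear}
Let $k$ be a field of characteristic not two. Assume that for some subgroup $\Delta\subset k^\times/k^{\times2}$ the assignment $u\mapsto\langle u\rangle$ identifies $W(k)$ with the group ring $\Zz[\Delta]$ or $\Ff_2[\Delta]$. Then $\Cc(k)$ admits a $W(k)_{(2)}$-linear structure which induces the identity on $\pi_0$.
\end{proposition}
\begin{proof}
We work in $\Cc(k)$, and write $E=(E_k)_{(2)}$. Let $s\colon A\to A$ be induced by the squaring map of $\Gm$. The morphism $\chi\circ s$ takes $\iota$ to an idempotent of the local ring $W(k)_{(2)}$, that is, to $0$ or $1$. By \rref{prop:chi} it is therefore homotopic, as a morphism of $E_\infty$-algebras, to the augmentation or to $\chi$. The second case is excluded, because $\langle t^2\rangle\neq\langle t\rangle$ in $W(k(t))_{(2)}$.

Thus the morphism $\EM(k^\times)\to\gl(E)$ of \eqref{eq:strict} factors through the cofibre of the multiplication by $2$ on $\EM(k^\times)$. That cofibre is an $\EM\Zz$-module, hence has $\EM(k^\times/k^{\times2})$ as a direct summand. Restricting to $\Delta$, we get a morphism of $E_\infty$-rings $\Ss[\Delta]\to E$ mapping $u$ to $\langle u\rangle$.

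Set $R_0=\Zt$ if $W(k)=\Zz[\Delta]$, and $R_0=\Ff_2$ otherwise. There is an $E_2$-map $\EM R_0\to E$. In the first case this is \rref{th:linear}. In the second case $-1=1$ in $\pi_0E$, so that $g$ itself becomes null in $\Omega^\infty\Sigma^3\gl(E)$, and we argue as in \eqref{eq:Thom} with $Y=\Omega^2S^3$. The required morphism is
\[
\EM(R_0[\Delta])=\EM R_0\wedge\Ss[\Delta]\to E\wedge E\to E.\qedhere
\]
\end{proof}

\begin{example}
\label{ex:fields}
The assumption of \rref{prop:W_linear} holds for real closed fields, for quadratically closed fields, and for $\Ff_q$ when $q\equiv1 \bmod 4$. By Springer's theorem it is inherited by a complete discretely valued field from its residue field. So it holds for iterated Laurent series over any of these fields, and for $\Qq_p$ when $p\equiv1\bmod4$.
\end{example}

\section{The algebraic model}

\subsection{The quantum Weyl algebra}
In this section $R$ is a commutative ring. Gradings are homological, and modules are left modules.

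\begin{definition}
We let $\Ac_R$ be the graded $R$-algebra generated by $\beta$ in degree $4$ and $\varphi$ in degree $-4$, subject to the relation
\begin{equation}
\label{eq:Weyl}
\varphi\beta-9\beta\varphi=8.
\end{equation}
We view it as a dg algebra with zero differential. We denote by $\Dc_R\subset\Der(\Ac_R)$ the full subcategory of those $M$ such that each element of $H_*(M)$ is killed by a power of $\varphi$. It is a localising subcategory.
\end{definition}

\begin{lemma}
\label{lemm:Weyl}
The monomials $\beta^i\varphi^j$ form an $R$-basis of $\Ac_R$. If $B$ is an $E_1$-algebra in $\Der(R)$, every morphism of graded $R$-algebras $\Ac_R\to H_*(B)$ is induced by a morphism of $E_1$-algebras $\Ac_R\to B$.
\end{lemma}
\begin{proof}
Let $\widetilde{\Ac}$ be the free graded algebra $R\langle\beta,\varphi,r\rangle$, where $\deg r=1$, with the differential given by $d\beta=d\varphi=0$ and $dr=\varphi\beta-9\beta\varphi-8$. For a word $w$ in $\beta,\varphi,r$, let $\overline{w}$ be the word obtained by replacing each $r$ with $\varphi\beta$. We well-order the words in $\beta,\varphi$ first by length, and then lexicographically with $\beta<\varphi$. Filtering by $\overline{w}$ gives an increasing filtration of $\widetilde{\Ac}$ by subcomplexes.

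The graded piece indexed by a word $v$ has a basis consisting of the words $w$ such that $\overline{w}=v$, and its differential is induced by $r\mapsto\varphi\beta$. Two occurrences of $\varphi\beta$ in $v$ cannot overlap. Up to a shift, this piece is thus the tensor product, over these occurrences, of copies of the contractible complex $R\xrightarrow{\id}R$. It is acyclic unless $v=\beta^i\varphi^j$. Hence $H_*(\widetilde{\Ac})$ is free on the monomials $\beta^i\varphi^j$. In particular, for the additional grading given by the number of letters $r$, the homology is concentrated in degree zero, where it equals $\Ac_R$. This proves the first statement, and shows that $\widetilde{\Ac}\to\Ac_R$ is a quasi-isomorphism.

We may represent $B$ by a dg algebra \cite[Proposition~7.1.4.6]{HA}. Choose cycles representing the images of $\beta$ and $\varphi$, and a chain bounding the relation \eqref{eq:Weyl}. This defines a morphism $\widetilde{\Ac}\to B$.
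\end{proof}

\begin{para}
\label{p:P}
Let $P=\Ac_R/\Ac_R\varphi$. By \rref{lemm:Weyl} we have $P=R[\beta]$, where $\varphi(\beta^n)=(9^n-1)\beta^{n-1}$, and right multiplication by $\varphi$ gives a free resolution
\[
0\to\Sigma^{-4}\Ac_R\to\Ac_R\to P\to0.
\]
Thus $P$ is compact, and we have, naturally in $M\in\Der(\Ac_R)$,
\begin{equation}
\label{eq:map_P}
\map(P,M)\simeq\fib(\varphi\colon M\to\Sigma^4M).
\end{equation}
If $M\in\Dc_R$ and this spectrum vanishes, then $\varphi$ is both bijective and locally nilpotent on $H_*(M)$, so that $M=0$. Therefore $P$ is a compact generator of $\Dc_R$.
\end{para}

\subsection{Connective Witt theory}
From now on $k$ is a field of characteristic not two, and we set $W=W(k)_{(2)}$.

\begin{para}
\label{p:BH}
Let $\kw\in\Cc(k)$ be the $2$-localisation of the connective cover, for the homotopy $t$-structure, of the spectrum representing Witt groups. Let $\HW\in\SH(k)[\eta^{-1}]$ represent cohomology with coefficients in the Witt sheaf. We will use the following facts from \cite{BH}.
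\begin{enumerate}[(i)]
\item\label{p:BH:kw}
The spectra $\kw$ and $\HW$ are $E_\infty$-rings with compatible symplectic orientations. We have $\pi_*\kw=W[\beta]$ with $\deg\beta=4$. The cofibre of $\beta\colon\Sigma^4\kw\to\kw$ is $\HW_{(2)}$, which lies in the heart of the homotopy $t$-structure.

\item\label{p:BH:psi}
The third Adams operation is a ring morphism $\psi\colon\kw\to\kw$ such that $\psi(\beta)=9\beta$ \cite[Theorem~3.1]{BH}.

\item\label{p:BH:fib}
There is a map $\varphi\colon\kw\to\Sigma^4\kw$ such that $\beta\varphi=\psi-\id$, and the unit of $\kw$ fits into a fibre sequence $\Un\to\kw\xrightarrow{\varphi}\Sigma^4\kw$ in $\Cc(k)$ \cite[Theorem~1.1]{BH}.

\item\label{p:BH:Borel}
The ring $\kw^*(\HP^\infty)$ consists of the homogeneous power series in the Borel class $e\in\kw^2(\HP^\infty)$, which lifts the Witt class of the universal rank two symplectic bundle $(U,\omega)$. We have $\psi(e)=e(1-\beta e^2/3)$ \cite[Remark~4.18]{BH}.
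\end{enumerate}
The last formula is the stable form of the identity $\psi^3(U)=U^3-3U$ in the $\lambda$-ring constructed in \cite{FH}.
\end{para}

\begin{lemma}
\label{lemm:relation}
The graded endomorphisms $\beta$ and $\varphi$ of $\kw$ satisfy the relation \eqref{eq:Weyl}.
\end{lemma}
\begin{proof}
By \dref{p:BH}{p:BH:psi} we have $\psi\beta=9\beta\psi$, hence
\[
\beta\varphi\beta=\psi\beta-\beta=9\beta(\id+\beta\varphi)-\beta=\beta(9\beta\varphi+8).
\]
Therefore the endomorphism $\varphi\beta-9\beta\varphi-8$ of $\Sigma^4\kw$ factors through the fibre $\Sigma^{-1}\HW_{(2)}$ of $\beta$. But every map $\Sigma^4\kw\to\Sigma^{-1}\HW_{(2)}$ vanishes, since $\kw$ is connective and $\HW_{(2)}$ lies in the heart.
\end{proof}

\subsection{The comparison}

\begin{para}
\label{p:G}
Let us fix an $R$-linear structure on $\Cc(k)$, in one of the following two situations:
\begin{enumerate}[(a)]
\item $R=\Zt$, which is always possible by \rref{th:linear},
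\item $R=W$ and the structure induces the identity on $\pi_0$, as in \rref{prop:W_linear}.
\end{enumerate}
Applying the functor $\Gamma$ of \rref{p:linear} to the internal endomorphism algebra of $\kw$ gives an $E_1$-algebra in $\Der(R)$, whose homology is the ring of graded endomorphisms of $\kw$. By \rref{lemm:relation} and \rref{lemm:Weyl} it receives a morphism from $\Ac_R$ realising $\beta$ and $\varphi$, and we choose one. By adjunction $\kw$ becomes a module over the image of $\Ac_R$ in $\Cc(k)$, and so does $\kw\wedge X$ for any $X \in \Cc(k)$. We obtain a functor
\[
G\colon\Cc(k)\to\Der(\Ac_R), \qquad X\mapsto\Gamma(\kw\wedge X),
\]
such that $H_*(G(X))=\kw_*(X)$ as $\Ac_R$-modules.

The functor $G$ preserves colimits, since $\Un$ is compact. When $X$ is the suspension spectrum of a smooth scheme, we have $\kw_n(X)=0$ for $n<0$ by Morel's connectivity theorem \cite{Mor}, so that $G(X)\in\Dc_R$. It follows that $G$ takes values in $\Dc_R$.
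\end{para}

\begin{theorem}
\label{th:model}
In the situation of \rref{p:G}, the functor $G\colon\Cc(k)\to\Dc_R$ has a left adjoint $F$. We have $F(P)\simeq\Un$, and there is a natural equivalence
\[
M\Lotimes_RW\xrightarrow{\sim}GF(M) \quad \text{for $M\in\Dc_R$}.
\]
If $R=W$, then $F$ is an equivalence between $\Dc_R$ and the full subcategory of cellular objects in $\Cc(k)$.
\end{theorem}
\begin{proof}
By \eqref{eq:map_P} and \dref{p:BH}{p:BH:fib} we have, naturally in $X\in\Cc(k)$,
\[
\map(P,G(X))\simeq\map\big(\Un,\fib(\varphi)\wedge X\big)\simeq\map(\Un,X).
\]
The objects $M\in\Dc_R$ such that $\map(M,G(-))$ is corepresentable form a localising subcategory. It contains $P$, hence is all of $\Dc_R$ by \rref{p:P}. So the left adjoint $F$ exists, and $F(P)\simeq\Un$. Moreover the unit $P\to G(\Un)$ of the adjunction maps $1$ to $1\in\pi_0\kw$.

Choose a morphism $c\colon W\to\Gamma(\Un)$ in $\Der(R)$ inducing the identity on $H_0$. When $R=W$ we take the unit. When $R=\Zt$ such a morphism exists because every complex over this ring is the sum of its shifted homology groups. As $\Gamma$ is lax monoidal, we have natural $\Ac_R$-linear maps $G(X)\Lotimes_R\Gamma(\Un)\to G(X)$. Using the unit of the adjunction and $c$, we obtain a natural transformation
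\[
\theta_M\colon M\Lotimes_RW\to GF(M)\Lotimes_R\Gamma(\Un)\to GF(M).
\]
On homology $\theta_P$ is the map $R[\beta]\otimes_RW\to W[\beta]$ which commutes with $\beta$ and sends $1\otimes w$ to $w$. Thus $\theta_P$ is an equivalence. Both the source and the target of $\theta$ preserve colimits, so $\theta_M$ is an equivalence for every $M\in\Dc_R$.

When $R=W$, the transformation $\theta$ is the unit of the adjunction, and so $F$ is fully faithful. Its essential image is then the localising subcategory generated by $F(P)\simeq\Un$.
\end{proof}

The theorem implies that computations with cellular spectra over $\Rr$ may be transported to any other field, even of positive characteristic:

\begin{corollary}
There is a colimit-preserving functor $\Phi$ from the category of cellular objects of $\Cc(\Rr)$ to $\Cc(k)$ such that $\Phi(\Un)\simeq\Un$ and, for $X,Y$ cellular with $X$ compact, there is a split exact sequence
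\[
0\to[X,Y]\otimes W(k)\to[\Phi X,\Phi Y]\to\Tor([\Sigma^{-1}X,Y],W(k))\to0.
\]
\end{corollary}
\begin{proof}
Take $R=\Zt=W(\Rr)_{(2)}$, and let $\Phi$ be the functor $G$ over $\Rr$ followed by the functor $F$ over $k$. For $M,N\in\Dc_R$ with $M$ compact, we have by \rref{th:model}
\[
\map(FM,FN)\simeq\map(M,N\Lotimes_RW)\simeq\map(M,N)\Lotimes_RW.
\]
We conclude using the universal coefficient theorem for complexes over $\Zt$.
\end{proof}

The next statement permits to recognise objects in the image of $F$.

\begin{proposition}
\label{prop:recognition}
Take $R=\Zt$. Let $M$ be a graded $\Ac_R$-module which is bounded below and free as a graded $R[\beta]$-module. Let $X\in\Cc(k)$ be cellular, and $f\colon M\to\kw_*(X)$ an $\Ac_R$-linear map whose $W$-linear extension $M\otimes_RW\to\kw_*(X)$ is bijective. Then $X\simeq F(M)$.
\end{proposition}
\begin{proof}
Let $M_{(n)}\subset M$ be the $R[\beta]$-submodule generated by the homogeneous elements of degrees at most $n$. It is stable under $\varphi$ by \eqref{eq:Weyl}. The quotient $M_{(n)}/M_{(n-1)}$ is free over $R[\beta]$ on generators of degree $n$ which are killed by $\varphi$, hence is a sum of copies of $\Sigma^nP$. It follows from \rref{p:P} that $M$ has projective dimension at most one over $\Ac_R$. Therefore $f$ is induced by a morphism $M\to G(X)$ in $\Dc_R$. By \rref{th:model} the adjoint morphism $F(M)\to X$ induces on $\kw_*$ the $W$-linear extension of $f$. It is thus bijective on $\pi_*$ by \dref{p:BH}{p:BH:fib}, and its source and target are cellular.
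\end{proof}

\section{Hyperbolic cobordism}

\subsection{The ring \texorpdfstring{$\Lambda$}{Lambda} and the groups \texorpdfstring{$C_n$}{Cn}}
This section contains no motivic homotopy theory. We define the objects appearing in Theorem~\ref{intro:MH}, and relate them to symplectic cobordism.

\begin{para}
\label{p:B}
Consider the graded ring $\Bc=\Zz[\beta,b_1,b_2,\dots]$, where $\deg\beta=4$ and $\deg b_i=4i$. We set $b_0=1$, and denote by $\Bc_n$ the component of degree $4n$. We define a graded ring endomorphism $\psi$ of $\Bc[1/3]$ by $\psi(\beta)=9\beta$ and the identity of power series in $x$
\begin{equation}
\label{eq:psi_b}
\sum_{i\geq0}\psi(b_i)\,x^{i+1}(1+\beta x/3)^{2i+2}=\sum_{i\geq0}b_ix^{i+1}.
\end{equation}
It is the identity modulo $\beta$, and we set $\varphi=(\psi-\id)/\beta$. The relation \eqref{eq:Weyl} holds, so that $\Bc_{(2)}$ is a module over $\Ac=\Ac_{\Zt}$.
\end{para}

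\begin{definition}
We let $\Lambda\subset\Bc$ be the subring of elements fixed by $\psi$, and set $\Lambda_n=\Lambda\cap\Bc_n$ and
\[
C_n=\coker\big(\varphi\colon(\Bc_n)_{(2)}\to(\Bc_{n-1})_{(2)}\big).
\]
\end{definition}

\begin{lemma}
\label{lemm:rational}
Reduction modulo $\beta$ induces an isomorphism $\Lambda\otimes\Qq\simeq\Qq[b_1,b_2,\dots]$, and the groups $C_n$ are finite.
\end{lemma}
\begin{proof}
The endomorphism $\psi$ preserves the finite filtration of $\Bc_n\otimes\Qq$ by the powers of $\beta$, and acts by $9^j$ on its $j$-th graded piece. Hence $\psi-\id$ is bijective on $\beta\Bc_{n-1}\otimes\Qq$, and vanishes on the quotient by that subspace. Both statements follow.
\end{proof}

\begin{example}
\label{ex:low}
From \eqref{eq:psi_b} we get $\varphi(\beta)=8$ and $\varphi(b_1)=-2/3$. Thus $\Lambda_1$ is generated by $\beta+12b_1$, and $C_1=\Zz/2$. In the next degree we have $\varphi(\beta^2)=80\beta$ and
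\[
\varphi(\beta b_1)=8b_1-6\beta, \qquad \varphi(b_1^2)=\tfrac49\beta-\tfrac43b_1, \qquad \varphi(b_2)=\tfrac79\beta-\tfrac43b_1,
\]
so that $C_2=\Zz/4$.
\end{example}

\begin{proposition}
\label{prop:MSp}
We have $\Bc\simeq\ku_{4*}(\MSp)$, with $\psi$ corresponding to the third Adams operation, and
\[
\Lambda\simeq\Ext^{0,*}_{\MU_*\MU}(\MU_*,\MU_*\MSp).
\]
In addition $\Lambda[1/2]=\pi_*(\MSp)[1/2]$, and reduction modulo $\beta$ is the Hurewicz map to $H_*(\MSp;\Zz[1/2])$.
\end{proposition}
\begin{proof}
Write $\ku_*=\Zz[t]$, and $\beta=t^2$. The $\ku$-cohomology of the quaternionic projective space is topologically generated by a class $x$ of degree $4$ which restricts to $(L+L^{-1}-2)/\beta$ on $\mathbb{CP}^\infty$, where $L$ is the tautological line bundle. From
\[
L^3+L^{-3}-2=(L+L^{-1}-2)(L+L^{-1}+1)^2
\]
we deduce that $\psi^3(x)=x(1+\beta x/3)^2$. It is classical that $\ku_*(\MSp)=\Zz[t,b_1,b_2,\dots]$, where $\sum b_ix^{i+1}$ is, up to sign, the image of the universal class in the $\MSp$-cohomology of the quaternionic projective space. This class is fixed by $\psi^3\wedge\id$, which gives \eqref{eq:psi_b}.

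The subring $V=\pi_*(\MSp)\otimes\Qq$ of $\Bc\otimes\Qq$ is fixed by $\psi$, and maps bijectively to $H_*(\MSp;\Qq)=\Qq[b_1,b_2,\dots]$. It thus equals $\Lambda\otimes\Qq$ by \rref{lemm:rational}. So $\Lambda$ consists of the elements of $V$ which are integral in $\ku_*(\MSp)$, or equivalently in $\KU_*(\MSp)$. On the other hand the $\Ext$-group of the statement consists of the elements of $V$ which are integral in the torsion-free group $\MU_*(\MSp)$. The second condition implies the first, using the orientation $\MU\to\KU$. Conversely, an element satisfying the first condition is integral in $\KU_*(\MU\wedge\MSp)$. Now $\MU\wedge\MSp$ is a sum of suspensions of $\MU$, and by the Hattori--Stong theorem \cite{Hat} an element of $\MU_*\otimes\Qq$ which is integral in $\KU_*(\MU)$ lies in $\MU_*$. So the two conditions are equivalent.

Finally, at an odd prime $\MSp$ is a sum of suspensions of the Brown--Peterson spectrum \cite{BP}, so that its homotopy groups coincide with the $\Ext$-group.
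\end{proof}

\begin{proposition}
\label{prop:mod2}
Let $K$ and $Q$ be the kernel and the cokernel of $\varphi\colon\Bc/2\to\Bc/2$.
\begin{enumerate}[(i)]
\item\label{prop:mod2:K}
The ring $K$ is polynomial over $\Ff_2$ on $\beta$ and on elements $y_i$ of degree $4i$, for $i\geq1$ and $i\neq2$.
\item\label{prop:mod2:Q}
We have $Q=\Bc/(2,\beta)$. This is a free $K/\beta$-module with basis $b_{2j}$, for $j\geq0$.
\end{enumerate}
In particular $C_n/2$ has dimension $p(n-1)$ over $\Ff_2$ for $n\geq 1$.
\end{proposition}
\begin{proof}
Modulo $2$ we have $\psi(\beta)=\beta$ and $x(1+\beta x/3)^2=x+\beta^2x^3$. Therefore $\varphi=\beta\delta$, where $\delta=(\psi-\id)/\beta^2$ is an $\Ff_2[\beta]$-linear endomorphism of $\Bc/2$. Its reduction modulo $\beta$ is a derivation $D$ of $\Ff_2[b_1,b_2,\dots]$. By \eqref{eq:psi_b} we have
\[
D(b_{2j})=b_{2j-2} \quad\text{and}\quad D(b_{2j-1})=0 \qquad \text{for $j\geq1$}.
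\]
The derivation $D$ lowers degrees, hence is locally nilpotent. It is surjective, because for any $m$ the finite sum $\sum_{j\geq0}b_{2j+2}D^j(m)$ is mapped to $m$. By the graded Nakayama lemma $\delta$ is surjective. It follows that the image of $\varphi$ is the ideal generated by $\beta$, and that $K/\beta=\ker D$. The map $D^j$ induces a $(\ker D)$-linear injection
\[
\ker D^{j+1}/\ker D^j\to\ker D
\]
which sends $b_{2j}$ to $1$. So its source is freely generated by $b_{2j}$, and this proves \eqref{prop:mod2:Q}.

The pair $(\Ff_2[b_2,b_4,\dots],D)$ may be identified with $H_*(\mathrm{BU};\Ff_2)$ equipped with the cap product with the first Chern class, the element $b_{2j}$ corresponding to the class of $\mathbb{CP}^j$. As this cap product is surjective, the Gysin sequence identifies its kernel with $H_*(\mathrm{BSU};\Ff_2)$. That ring is polynomial, with one generator in each complex dimension $j\geq2$ (see \cite{Koc}). Adjoining the elements $b_{2j-1}$, we see that $\ker D$ is polynomial with one generator in each degree $4i$, for $i\geq 1$ and $i\neq2$. Lift these generators to elements $y_i\in K$. The morphism $\Ff_2[\beta,y_1,y_3,y_4,\dots]\to K$ is bijective modulo $\beta$. Since $\beta$ is a nonzerodivisor in $K$, it is bijective.
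\end{proof}

\subsection{The homology of \texorpdfstring{$\MH$}{MH}}

\begin{para}
\label{p:Haution}
Let $\Gr(n,s)$ be the Grassmannian of $n$-planes in $s$-space over $k$, and $\Uni_n$ its universal subbundle. The space $\MH_n$ is the colimit over $t$ of the Thom spaces $\Th_{\Gr(n,nt)}(\Uni_n\oplus\Uni_n)$. The commutative ring spectrum $\MH$ is the colimit of the spectra $\Sigma^{-4n,-2n}\Su\MH_n$, and its product is induced by the direct sum of bundles \cite[\S6.3]{Hau}. \emph{From now on we write $\MH$ for its image in $\SH(k)[\eta^{-1}]$.}

Let $A$ be an $\eta$-periodic commutative ring spectrum with a normalised symplectic orientation. We will use the following facts from \cite{Hau}.
\begin{enumerate}[(i)]
\item\label{p:Haution:Thom}
Each vector bundle $V\to X$ of rank $n$ has a class $\hypo_V\in A^{2n}(\Th_X(V\oplus V))$, which freely generates $A^*(\Th_X(V\oplus V))$ over $A^*(X)$. These classes are natural, multiplicative and normalised \cite[\S2.2]{Hau}.

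\item\label{p:Haution:p}
There are Pontryagin classes $p_i(V)\in A^{4i}(X)$ satisfying the Whitney sum formula. When $V$ has rank two, the class $p_1(V)$ is the pullback of $\hypo_V$ along the zero-section. It equals the second Borel class of the hyperbolic symplectic bundle $V\oplus V^\vee$ \cite[\S4.3]{Hau}.

\item\label{p:Haution:Gr}
We have $A^*(\Gr(2r,2d))=A^*(k)\otimes\Zz[p_1,\dots,p_r]/J$, where $J$ is generated by the homogeneous components of $(1+p_1+\dots+p_r)^{-1}$ of degrees greater than $4(d-r)$. The ring $A^*(\BGL_{2r})$ is the limit of these rings, and consists of the homogeneous power series in $p_1,\dots,p_r$ \cite[\S5.2, \S5.3]{Hau}.
\end{enumerate}
Note that $\Zz[p_1,\dots,p_r]/J$ is, up to the grading, the cohomology ring of the complex Grassmannian of $r$-planes in $d$-space. It is thus free of finite rank over $\Zz$. We will write $x=p_1\in A^4(\BGL_2)$, and $\hypo\in A^4(\MH_2)$ for the Thom class.
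\end{para}

\begin{lemma}
\label{lemm:homology}
The spectrum $\MH$ is cellular. Let $A$ be $\kw$ or $\HW$. Then $A\wedge\MH_2$ is a free $A$-module, on classes dual to $\hypo x^i$ for $i\geq0$. If $b_i\in A_{4i}(\MH)$ denote their images, then $b_0=1$ and
\[
A_*(\MH)=(\pi_*A)[b_1,b_2,\dots].
\]
\end{lemma}
\begin{proof}
Let $X=\Th_{\Gr(2r,2d)}(\Uni_{2r}\oplus\Uni_{2r})$. By the Schubert stratification and homotopy purity, the spectrum $X$ is a finite extension of spheres. This proves that $\MH$ is cellular. It also shows that the $A$-module $A\wedge X$ is dualisable, and that its dual lies in the thick subcategory generated by $A$. The homotopy groups of the dual form the module $A^*(X)$, which is free of finite rank by \dref{p:Haution}{p:Haution:Thom} and \dref{p:Haution}{p:Haution:Gr}. Hence $A\wedge X$ is free, and $A_*(X)$ is dual to $A^*(X)$. Letting $d$ grow, we find that $A\wedge\MH_{2r}$ is free, and that the Thom isomorphism identifies $A_*(\MH_{2r})$ with the graded dual of $\Zz[p_1,\dots,p_r]$, tensored with $\pi_*A$.

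By the multiplicativity of the Thom classes and the Whitney sum formula, the product $(\MH_2)^{\wedge r}\to\MH_{2r}$ induces in homology the dual of the inclusion of the symmetric polynomials into $\Zz[x_1,\dots,x_r]$. Thus $A_*(\MH_{2r})$ is the $r$-th symmetric power of $A_*(\MH_2)$. The transition map to $A_*(\MH_{2r+2})$ is the product with the class of a fibre of $\MH_2$, which is the class dual to $\hypo$. We conclude by taking the colimit over $r$.
\end{proof}

\begin{para}
\label{p:numbers}
The proof shows that the monomials in the $b_i$ are dual to the products of the stable Thom class with the monomial symmetric functions in the Pontryagin roots $x_1,x_2,\dots$. The same description applies to the elements $b_i\in H_*(\MSp;\Zz)$ of \rref{prop:MSp}, with the roots of the symplectic Pontryagin class.
\end{para}

\begin{proposition}
\label{prop:kwMH}
The isomorphism $W\otimes\Bc\simeq\kw_*(\MH)$ of \rref{lemm:homology} is compatible with $\psi$ and $\varphi$. Taking $R=\Zt$ in \rref{th:model}, we have
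\[
\MH_{(2)}\simeq F\big(\ku_{4*}(\MSp)_{(2)}\big).
\]
\end{proposition}
\begin{proof}
The hyperbolic symplectic bundle $U\oplus U^\vee$ over $\HP^\infty$ is the orthogonal sum of $(U,\omega)$ and $(U,-\omega)$, whose Borel classes are $e$ and $-e$. By \dref{p:Haution}{p:Haution:p}, the pullback $\kw^*(\BGL_2)\to\kw^*(\HP^\infty)$ thus maps $x$ to $-e^2$. In particular it is injective, and \dref{p:BH}{p:BH:Borel} yields
\[
\psi(x)=x(1+\beta x/3)^2\in\kw^4(\BGL_2).
\]

Let $\rho\in\MH^4(\MH_2)$ be the canonical map, and $y\in\MH^4(\BGL_2)$ its pullback along the zero-section. By \rref{lemm:homology} we have
\[
(\kw\wedge\MH)^*(\MH_2)=\Hom_{\pi_*\kw}(\kw_*(\MH_2),\kw_*(\MH)),
\]
and by definition of the $b_i$ the image of $\rho$ in this group is $\sum b_i\hypo x^i$. Pulling back along the zero-section, we find that $y$ has image
\[
\sum_{i\geq0}b_ix^{i+1}\in(\kw\wedge\MH)^4(\BGL_2).
\]
This element is therefore fixed by the ring morphism $\psi\wedge\id$. That morphism may be applied termwise, as one sees by restricting to finite Grassmannians. So the relation \eqref{eq:psi_b} holds over $\kw_*(\MH)$, and it determines the elements $\psi(b_i)$. This proves the compatibility with $\psi$. The compatibility with $\varphi$ follows, since $\beta$ is a nonzerodivisor in $\kw_*(\MH)$. The last statement is now a consequence of \rref{prop:recognition} and \rref{prop:MSp}.
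\end{proof}

\subsection{The coefficient ring}
We first deal with the odd primes.

\begin{lemma}
\label{lemm:odd}
Assume that $k=\Qq$. Then the Hurewicz map
\[
\pi_*(\MH)[1/2]\to\HW_*(\MH)[1/2]=\Zz[1/2][b_1,b_2,\dots]
\]
is injective, and its image is the reduction of $\Lambda[1/2]$ modulo $\beta$.
\end{lemma}
\begin{proof}
We invert $2$ throughout. Let $\gamma$ be the universal stable bundle over $\BO$, and $M_j$ the Thom spectrum of the sum of $j$ copies of $\gamma$. The equivalence of \rref{p:real} takes $\MH$ to $M_2$. It takes $\HW$ to $\EM\Zz[1/2]$, because $W(\Qq)[1/2]=\Zz[1/2]$. Up to units, hyperbolic Thom classes are taken to topological Thom classes. Hence $x$ is taken to a unit multiple of the Euler class of the double of the universal bundle over $\BO(2)$, that is, to a unit multiple of its first Pontryagin class. Such a unit $u$ rescales the Hurewicz map in degree $4n$ by $u^n$, which does not affect its image. In view of \rref{p:numbers}, we may thus replace the map of the statement with the map which associates to an element of $\pi_*(M_2)$ its Pontryagin numbers with respect to $\gamma$.

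The maps $\BO\to\BO$ and $\BO\to\mathrm{BSp}$ classifying $\gamma\oplus\gamma$ and $\gamma\otimes_{\Rr}\mathbb{H}$ induce maps of Thom spectra
\[
M_2\leftarrow M_4\to\MSp.
\]
The total Pontryagin class, resp.\ the total symplectic Pontryagin class $\prod(1+x_j)$, pulls back to $p(\gamma)^2$. Since $2$ is inverted, both maps are therefore bijective in cohomology, hence are equivalences. Moreover the resulting equivalence $M_2\simeq\MSp$ matches the Thom classes and the Pontryagin numbers. The lemma now follows from \rref{prop:MSp} and \rref{lemm:rational}.
\end{proof}

\begin{theorem}
\label{th:MH}
Let $k$ be a field of characteristic not two.
\begin{enumerate}[(i)]
\item\label{th:MH:odd}
We have $\pi_{4n-1}(\MH)\simeq W(k)\otimes C_n$ for $n\geq1$. The group $\pi_m(\MH)$ vanishes when $m<0$, and when $m$ is congruent to $1$ or $2$ modulo $4$.

\item\label{th:MH:even}
There is a morphism of graded rings $\Lambda\to\pi_*(\MH)$ inducing split exact sequences
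\[
0\to W(k)\otimes\Lambda_n\to\pi_{4n}(\MH)\to\Tor(W(k),C_n)\to0.
\]

\item\label{th:MH:square}
If $-1$ is a square in $k$, then the $W(k)$-algebra $\pi_*(\MH)$ is the quotient of the polynomial algebra on $\beta$, on $y_i$ for $i\geq1$ and $i\neq2$, and on $\sigma_j$ for $j\geq0$, by the relations $\beta\sigma_j=0$ and $\sigma_i\sigma_j=0$ for all $i,j\geq0$. Here $\deg\beta=4$, $\deg y_i=4i$ and $\deg\sigma_j=8j+3$.
\end{enumerate}
\end{theorem}
\begin{proof}
By \rref{prop:kwMH} and \dref{p:BH}{p:BH:fib} we have exact sequences
\begin{equation}
\label{eq:les}
0\to\pi_{4n}(\MH)_{(2)}\to W\otimes\Bc_n\xrightarrow{\id\otimes\varphi}W\otimes\Bc_{n-1}\xrightarrow{\partial}\pi_{4n-1}(\MH)_{(2)}\to0,
\end{equation}
and the remaining $2$-local homotopy groups vanish. The map $\varphi\colon(\Bc_n)_{(2)}\to(\Bc_{n-1})_{(2)}$ between free $\Zt$-modules has kernel $(\Lambda_n)_{(2)}$ and cokernel $C_n$. The universal coefficient theorem thus yields the $2$-localisations of \eqref{th:MH:odd} and \eqref{th:MH:even}, the ring morphism $f'\colon\Lambda\to\pi_*(\MH)_{(2)}$ being induced by the inclusion $\Lambda\subset\Bc$.

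There is also a ring morphism $f''\colon\Lambda\to\pi_*(\MH)[1/2]$ inducing an isomorphism
\[
W(k)\otimes\Lambda[1/2]\simeq\pi_*(\MH)[1/2].
\]
Indeed in characteristic zero this follows from \rref{lemm:odd} and \eqref{eq:real_bc}, and in positive characteristic both sides vanish. In particular the groups $\pi_m(\MH)$ are $2$-primary torsion unless $m$ is a nonnegative multiple of $4$, and \eqref{th:MH:odd} follows.

By \eqref{eq:les} and \rref{lemm:rational}, the Hurewicz map $\pi_*(\MH)\otimes\Qq\to\HW_*(\MH)\otimes\Qq$ is bijective. Its composites with $f'$ and $f''$ are both given by reduction modulo $\beta$. Hence $f'$ and $f''$ agree rationally. Any abelian group $N$ is the fibre product of $N_{(2)}$ and $N[1/2]$ over $N\otimes\Qq$, so they glue to a ring morphism $\Lambda\to\pi_*(\MH)$. The induced map $W(k)\otimes\Lambda_n\to\pi_{4n}(\MH)$ is bijective after inverting $2$, and after localising at $2$ it is injective with cokernel $\Tor(W(k),C_n)$. This gives the exact sequence of \eqref{th:MH:even}. A section of the $2$-localised sequence lands in the torsion subgroup of $\pi_{4n}(\MH)_{(2)}$, which is a subgroup of $\pi_{4n}(\MH)$. So the sequence splits.

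Finally assume that $-1$ is a square in $k$. Then $W(k)=W$ is an $\Ff_2$-algebra, and $\MH$ is $2$-local. In the notation of \rref{prop:mod2}, the sequences \eqref{eq:les} identify the ring $\pi_{4*}(\MH)$ with $W\otimes_{\Ff_2}K$. As $\varphi\wedge\id$ commutes with the action of $\MH$, the map $\partial$ identifies $\pi_{4*-1}(\MH)$ with the module $W\otimes_{\Ff_2}Q$ over that ring, with a shift of degrees by three. Set $\sigma_j=\partial(b_{2j})$. The products $\sigma_i\sigma_j$ vanish, since their degrees are congruent to $2$ modulo $4$. Thus \eqref{th:MH:square} follows from \rref{prop:mod2}.
\end{proof}

Together with \rref{lemm:rational}, \rref{prop:MSp} and \rref{prop:mod2}, this proves Theorem~\ref{intro:MH}. Over $\Rr$, the quotient of $\pi_*(\MH)$ by its torsion is exactly the ring $\Lambda$. Over any field of characteristic not two, we have $\pi_3(\MH)=W(k)/2$ and $\pi_7(\MH)=W(k)/4$ by \rref{ex:low}.

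\begin{corollary}
\label{cor:not_Sp}
The ring spectrum $\MH\in\SH(k)[\eta^{-1}]$ admits no symplectic orientation.
\end{corollary}
\begin{proof}
Such an orientation would provide a Borel class in $\MH^2(\HP^\infty)$. Since $\kw_*(\MH)$ is concentrated in degrees divisible by $4$, its image in $(\kw\wedge\MH)^2(\HP^\infty)$ would have the form $a_0e+a_1e^3+\cdots$, with $a_0\in W^\times$ and $a_1\in W\otimes\Bc_1$. This series is fixed by $\psi\wedge\id$. By \dref{p:BH}{p:BH:Borel}, comparing the coefficients of $e^3$ gives $\psi(a_1)-a_0\beta/3=a_1$, so that $\varphi(a_1)=a_0/3$ is invertible in $W$. But $\varphi(W\otimes\Bc_1)=2W$ by \rref{ex:low}, and $2$ is not invertible in $W$.
\end{proof}

\end{document}
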